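\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Sha}{\operatorname{Sha}}
\newcommand{\San}{\operatorname{Sha}_{\mathrm{an}}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Aut}{\operatorname{Aut}}
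\newcommand{\AI}{\operatorname{AI}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\nr}{\operatorname{nr}}

\begin{document}

\title[The Birch and Swinnerton-Dyer formula modulo squares]{On the Birch and Swinnerton-Dyer formula modulo squares over quadratic extensions of totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve over a totally real field $F$, with a prime of multiplicative reduction. We prove the Birch and Swinnerton-Dyer formula for $E$, in analytic rank at most one and up to the square of a rational number, over every quadratic extension of $F$ in which the additive primes split. The curve need not come from $\Q$. The main step is a factorization, modulo rational squares, of the Petersson norm of the Hilbert newform of $E$ in terms of the period lattices of $E$. It also gives the rationality of the Birch and Swinnerton-Dyer quotient over $F$.
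\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real field of degree $d\geq 2$, and let $E/F$ be a modular elliptic curve with an invariant differential $\omega$. For $k$ equal to $F$ or to a quadratic extension of $F$, put
\[
\San(E/k)=\frac{\sqrt{D_k}\cdot (\#E(k)_{\rm tors})^2\cdot L^*(1,E/k)}
{\operatorname{Reg}(E/k)\cdot\prod_{w\mid\infty}P_w\cdot\prod_{w\nmid\infty}c_w\,|\omega/\omega_w|_w}.
\]
Here $L^*$ is the leading Taylor coefficient, $c_w$ is the Tamagawa number and $\omega_w$ is a N\'eron differential at $w$. The period $P_w$ is the integral over $E(k_w)$ of $|\omega|$ if $w$ is real, and of $|\omega\wedge\bar\omega|$ if $w$ is complex. The Birch and Swinnerton-Dyer formula asserts that $\San(E/k)=\#\Sha(E/k)$. By a theorem of Cassels, it predicts that the real number $\San(E/k)$ is a square.

\bigskip

For curves over $\Q$, squares of this kind appear in the formula of Gross--Zagier [GZ]. Mok [Mo] showed that certain normalized central values of such curves, twisted by quadratic characters of a real quadratic field, are squares. Barrios and Mok proved the following.

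\begin{theorem}[{[BM]}]
Let $E/\Q$ be semistable, and let $D>0$ be a fundamental discriminant prime to the conductor. If $E$ and its twist $E^D$ have analytic rank at most one, then the Birch and Swinnerton-Dyer formula holds modulo squares for $E$ if and only if it does for $E^D$.
\end{theorem}

The exact formula over $\Q$ in analytic rank at most one has since been announced in [OA].

\bigskip

Over a totally real field there is a further difficulty. The automorphic formulas involve periods on the $d$-dimensional Hilbert modular variety, whereas $E$ is parametrized only by Shimura curves. Relations between the two kinds of periods were conjectured by Oda [Od] and Shimura. Harris [Ha] and Yoshida [Yo] proved factorizations up to algebraic factors, and Ichino--Prasanna [IP] conjectured integral refinements. Guitart--Molina [GM] determined the ratios of the periods with different signs, up to rational factors. Even the rationality of $\San(E/F)$ in rank zero appears only as a conjecture in [Di, \S9] and [GM, \S1].

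\bigskip

Let $\mathcal X$ be the set of quadratic or trivial Hecke characters $\chi$ of $F$ such that:
\begin{itemize}
\item $\chi_\fq=1$ at every prime $\fq$ of additive reduction of $E$;
\item the twist $E^\chi/F$ has analytic rank at most one.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{main}
Suppose that $E/F$ has a prime of multiplicative reduction. Then for $\chi\in\mathcal X$ the number $\San(E^\chi/F)$ is rational, and its class in $\Q^\times/(\Q^\times)^2$ does not depend on $\chi$.
\end{theorem}

\begin{corollary}\label{cor}
Let $E$ be as in Theorem \ref{main}, and let $K/F$ be a quadratic extension, of any signature, in which the additive primes of $E$ split. Suppose that $E/F$ and its twist by $K$ both have analytic rank at most one. Then $\Sha(E/K)$ is finite, and
\[
\San(E/K)/\#\Sha(E/K)\in(\Q^\times)^2 .
\]
\end{corollary}

For semistable $E$ there is no local condition on $K$ or $\chi$. Over real quadratic fields modularity is automatic [FLS]. The case $\chi=1$ of Theorem \ref{main} gives the Birch and Swinnerton-Dyer formula over $F$ up to a rational factor, and in particular Deligne's conjecture for $L(1,E/F)$. We do not prove that the common class in Theorem \ref{main} is trivial.

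\bigskip

These results rest on a period relation. Let $\mathfrak n$ be the conductor of $E$ and $\phi$ its Hilbert newform. Put $\cP(E)=(8\pi^2)^d(\phi,\phi)_{U_0(\mathfrak n)}$, with the Petersson norm normalized as in [CST]. For a real place $v$ put $A_v=\int_{E_v(\C)}|\omega\wedge\bar\omega|$. If $d$ is odd, let $m(E)$ be the degree of a parametrization of $E$ by the Shimura curve of Eichler level $\mathfrak n$ whose quaternion algebra is split at all finite places. If $d$ is even, let $m(E)$ be the norm of a $\Q$-valued newform for $E$ on the totally definite algebra split at all finite places. The positive real number
\[
\kappa(E)=\frac{\cP(E)}{m(E)\prod_vA_v}
\]
is well defined modulo $(\Q^\times)^2$.

\begin{theorem}\label{period}
If $E/F$ has a prime of multiplicative reduction, then $\kappa(E)$ is the square of a rational number.
\end{theorem}

To prove this we compare two curves. The triple product formula, applied with two CM forms, gives multiplicative relations between central values twisted by Hecke characters of different infinity types. Relations of this shape underlie [Ha] and [IP]. We show that, in the quotient for two curves, each relation has a square root which is equivariant under $\Aut(\C)$. For a given automorphism we multiply the relations along a binary tree that it preserves. This carries the theorem from CM curves, where it follows from a theorem of Blasius, to $E$.

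\bigskip

In section 2 we recall the central value formulas, deduce Theorem \ref{main} from Theorem \ref{period}, and compute $\kappa$ for some CM curves. Section 3 contains the comparison of two curves and the proof of Theorem \ref{period}, subject to a non-vanishing statement, Lemma \ref{key}. That lemma is proved in section 4.

\section*{Notations}

We write $x\equiv y$ if $x/y\in(\Q^\times)^2$. The set of embeddings $F\to\R$ is $I$; the group $\Aut(\C)$ acts on it. The adeles of $F$ are $\A$. We write $D_k$ for the absolute value of the discriminant of $k$, $\cN$ for the absolute norm, and $\ff_\chi$ for the conductor of $\chi$. Quadratic characters are allowed to be trivial.

\bigskip

The unitary cuspidal representation of $\GL_2(\A)$ attached to $E$ is $\Pi$, and $\Delta_E$ is the minimal discriminant. For $v\in I$, the least positive real and imaginary periods of $\omega$ are $\Omega_v^+$ and $i\Omega_v^-$. We write $\AI$ for automorphic induction and $\nr$ for the reduced norm. A \emph{transfer} is always a Jacquet--Langlands transfer.

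\section{R\'esum\'e on central value formulas}

Let $\fD$ be a finite set of primes at which $\Pi$ is in the discrete series. If $d+\#\fD$ is even, there is a totally definite quaternion algebra $B$ with finite ramification $\fD$. If it is odd, there is a tower of Shimura curves $X$ over $F$ with finite ramification $\fD$. In either case the finite part of the transfer of $\Pi$ has a model over $\Q$, consisting of $\Q$-valued functions, or of parametrizations $X\to E$ tensored with $\Q$ [YZZ].

Let $x$ be a non-zero vector of this model, fixed by the unit group $U$ of an adelic order. In the first case put $m(x)=\sum_bx(b)^2/w_b$, where $b$ runs over $B^\times\backslash\widehat B^\times/U$ and $w_b$ is the order of the stabilizer modulo $\mathcal O_F^\times$. In the second case let $m(x)$ be the degree of $x$ on $X_U$. When $\fD$ consists of multiplicative primes and the order is an Eichler order of reduced discriminant $\mathfrak n$, the vector $x$ is unique up to $\Q^\times$, and we write $m(\fD)$ for $m(x)$. Thus $m(E)=m(\emptyset)$.

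\bigskip

The next lemma is a version modulo squares of the theorem of Ribet--Takahashi [RT], extended to totally real fields by Deines [De]. We follow [Mo, \S4], where it is proved in the cases needed there.

\begin{lemma}\label{RT}
If $\fD$ consists of multiplicative primes, then
\[
m(\fD)\equiv m(\emptyset)\prod_{\fq\in\fD}\ord_\fq\Delta_E .
\]
\end{lemma}

\begin{proof}
It is enough to compare two sets that differ by one prime $\fq$. One gives a curve $X$, and the other a definite algebra $B$. Shrink both level groups away from $\fq$ to the same small normal subgroup. This multiplies both values of $m$ by the same index, and it makes all $w_b$ equal to $1$.

The curve now has a regular semistable model over the maximal unramified extension of $\mathcal O_{F,\fq}$. The edges of its dual graph, with their natural orientation, are identified with the double coset space of $B$, compatibly with the Hecke action away from $\fq$. This is due to Carayol [Ca] if $\fq$ is in the level of $X$, and to \v Cerednik and Drinfeld if $\fq$ is in the discriminant (see [Va]).

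The character group of the toric part of the Jacobian is the first homology of the graph, and the monodromy pairing is the standard scalar product [Gr]. So a parametrization $x$ pulls back a generator of the character group of $E$ to a $\Z$-valued function $y$ on the edges, and functoriality of the pairing gives
\[
\textstyle\sum_by(b)^2=\deg(x)\cdot\ord_\fq\Delta_E .
\]
If $x$ comes from the original level, so does $y$. Since $y$ has the Hecke eigenvalues of $\Pi$, it is a rational newform.
\end{proof}

Let $\chi\neq\chi'$ be quadratic characters, let $K/F$ be the extension attached to $\eta=\chi\chi'$, and put $\chi_K=\chi\circ N_{K/F}$. Then
\[
L(s,E^\chi/K)=L(s,E^\chi/F)\,L(s,E^{\chi'}/F).
\]
We assume that any prime dividing both $\ff_\chi$ and $\ff_{\chi'}$ splits in $K$. We also assume that $\Pi$ is supercuspidal at these primes and at every additive prime not split in $K$.

Let $\fD$ be the set of primes $\fq$ at which $\Pi_\fq$ has a transfer to the division algebra that contains $\chi_{K,\fq}$. By Tunnell and Saito [Tu, Sa], these are the primes where $\epsilon(\Pi_\fq,\chi_{K,\fq})=-\eta_\fq(-1)$. Let $x$ be a rational generator of the line of test vectors of [CST], with $m(x)$ computed for their admissible order. If $\fD$ consists of multiplicative primes and the additive primes split in $K$, this is an Eichler order and $m(x)\equiv m(\fD)$. Let $e$ be the number of primes dividing $\mathfrak n$ that ramify in $K$, and put
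\[
\Lambda=\frac{2^{e}\,\cP(E)}{m(x)\,D_F\sqrt{\cN(\ff_\chi\ff_{\chi'})}}.
\]

\begin{proposition}\label{CST}
\begin{enumerate}
\item[(a)] If $K$ is CM and $L(1,E^\chi/K)\ne0$, then $L(1,E^\chi/K)\equiv\Lambda$.
\item[(b)] If $K$ is CM and $L(s,E^\chi/K)$ has a simple zero at $s=1$, then $L'(1,E^\chi/K)\equiv\Lambda\cdot\hat h_K(P)$ for a non-torsion point $P\in E^\chi(K)$.
\item[(c)] If exactly one real place $v$ splits in $K$ and $L(1,E^\chi/K)\neq0$, then $L(1,E^\chi/K)\equiv\Lambda\cdot(\Omega_v^{\pm})^2/A_v$, where $\pm1=\chi_v(-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parts (a) and (b) are [CST, Theorems 1.10 and 1.5]. If $\mathfrak c$ is the conductor of $\chi_K$, then $D_K\cN(\mathfrak c)^2=D_F^2\cN(\ff_\chi\ff_{\chi'})$. Our assumptions ensure that the Euler factors omitted in those theorems are $1$.

For (c) we use Waldspurger's formula [Wa] with the same finite test vectors, as in [CST, Theorem 1.8], and with the holomorphic vector at $v$. The factors at the finite places and at the real places other than $v$ are as in (a). Let $M$ denote Eichler's expression for the mass. Three things change at $v$.
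\begin{itemize}
\item The product of $L(1,\eta_v)$ and the integral of the normalized matrix coefficient changes from $2/\pi$ to $4$. (The Kirillov function is $ye^{-2\pi y}$ for $y>0$.)
\item The period $2\sum_t x(t)\chi_K(t)$, where $2$ is the volume of $\C^\times/\R^\times$, becomes $\int_\gamma x^*\omega$. Here $\gamma$ is a combination of closed geodesics with rational coefficients. We ignore rational unit indices, which occur squared.
\item The mean square of the form changes from $m(x)/M$ to $m(x)A_v/(8\pi M)$, because $X_U$ has hyperbolic area $4\pi M$.
\end{itemize}
So $|\sum_t x(t)\chi_K(t)|^2$ is replaced by $|\int_\gamma x^*\omega|^2/A_v$, with no further constant. (Over $\Q$ this is Popa's formula [Po].) Complex conjugation acts on $X\otimes_{F,v}\C$ by $[z,b]\mapsto[\bar z,b]$ [MS]. It therefore multiplies $\gamma$ by $\chi_v(-1)$, and $|\int_\gamma x^*\omega|\in\Q\,\Omega_v^\pm$.
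\end{proof}

We shall often use the theorem of Friedberg--Hoffstein [FH]. Suppose that a quadratic twist of $E$ has root number $+1$ (resp.\ $-1$). Then there is a twist of analytic rank $0$ (resp.\ $1$) by a character with the same components at any given finite set of places. The root number of $E^\chi$ is $\prod_v\epsilon(\frac12,\Pi_v\otimes\chi_v)\chi_v(-1)$. In this product a good prime contributes $1$. The factor at a multiplicative prime changes sign when $\chi_v=1$ is replaced by the unramified character of order two.

Suppose now that $E$ has a multiplicative prime, and let $\chi\in\mathcal X$. We can then find a CM field over which $E^\chi$ has analytic rank one. By [YZZ] and [Ne], the rank of $E^\chi(F)$ is its analytic rank and $\Sha(E^\chi/F)$ is finite. Write $s(\chi)=\San(E^\chi/F)$. The quotient $\San/\#\Sha$ is invariant under isogeny and restriction of scalars [Mi1], and finite Tate--Shafarevich groups of elliptic curves have square order. So for distinct $\chi,\chi'\in\mathcal X$, the group $\Sha(E^\chi/K)$ is finite and
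\begin{equation}\label{prod}
\San(E^\chi/K)\equiv s(\chi)s(\chi').
\end{equation}

\begin{proposition}\label{pair}
Let $\chi,\chi'\in\mathcal X$ have coprime conductors, and suppose that one of the cases (a), (b), (c) holds. Then $s(\chi)s(\chi')\equiv\kappa(E)$.
\end{proposition}

\begin{proof}
We compute the terms of $\San(E^\chi/K)$. Write $E^\chi$ as the twist by $\sqrt a$, with the differential $\omega/\sqrt a$. Since $K(\sqrt a)/K$ is unramified at the finite places, the factors $|a|_w^{-1/2}$ that this introduces cancel by the product formula. The periods then contribute $\prod_vA_v$ in cases (a) and (b). They contribute $(\Omega_v^\pm)^2\prod_{w\neq v}A_w$, up to a rational square, in case (c).

Two primes above a split prime of $F$ contribute equal factors. At a non-split prime $E$ is semistable, so N\'eron differentials are preserved by base change, and the factor $|\omega/\omega_w|_w$ is a square. It remains to list the Tamagawa numbers at the non-split multiplicative primes $\fq$. If $\fq$ is inert, then $\fq\in\fD$ and the Tamagawa number is $\ord_\fq\Delta_E$. If $\fq$ is ramified, then $\fq\in\fD$ exactly when $E^\chi/K_\fq$ has split reduction. The Tamagawa number is $2\ord_\fq\Delta_E$ in that case, and $2$ otherwise.

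The finite places thus contribute $2^e\prod_{\fq\in\fD}\ord_\fq\Delta_E$ modulo squares. In case (b), $\hat h_K(P)\equiv\operatorname{Reg}(E^\chi/K)$. Now apply Proposition \ref{CST}, Lemma \ref{RT} and \eqref{prod}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}, assuming Theorem \ref{period}]
By [FH], $\mathcal X$ contains characters of analytic rank zero with any prescribed signs at infinity, and with conductor prime to any given ideal.

Let $\chi_1,\chi_2\in\mathcal X$ have rank zero, and suppose that their signs differ at no more than one place. Choose $\chi_3\in\mathcal X$ of rank zero, with signs opposite to those of $\chi_1$ and with conductor prime to $\ff_{\chi_1}\ff_{\chi_2}$. Proposition \ref{pair} applies to $(\chi_1,\chi_3)$ and to $(\chi_2,\chi_3)$, so $s(\chi_1)\equiv s(\chi_2)$.

Changing one sign at a time, we see that all characters of rank zero give the same class $s$. Moreover $s^2\equiv\kappa(E)\equiv1$, so $s$ is rational. If $\chi\in\mathcal X$ has rank one, case (b) gives $s(\chi)s\equiv\kappa(E)$, and so $s(\chi)\equiv s$. This proves the theorem. The corollary follows from \eqref{prod}.
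\end{proof}

We end the section with the curves that will serve for comparison.

\begin{proposition}\label{CM}
Let $p\geq7$ be a prime that splits completely in $F$ and is congruent to $3$ modulo $4$. Let $E/F$ be the curve $y^2=x^3-px$. Let $\fp\mid p$, and let $K_\fp/F_\fp$ be a ramified quadratic extension.
\begin{enumerate}
\item[(i)] $\Pi_\fp$ is supercuspidal. The restriction of its transfer to $K_\fp^\times$ is the sum of the trivial character and a character of order two.
\item[(ii)] $\kappa(E)\equiv1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Inertia at $\fp$ acts through a cyclic group of order $4$, and $4\nmid p-1$. So $\Pi_\fp$ is supercuspidal of depth zero. Its transfer is a two-dimensional irreducible representation of a dihedral group of order $2(p+1)$, in which $K_\fp^\times$ maps onto the group generated by a reflection. This gives (i).

Let $\alpha$ be the quadratic character attached to $K_\fp$. By (i), replacing $\chi_\fp=1$ by $\alpha$ changes the root number of a twist. Write $I=\{v_1,\dots,v_d\}$. By [FH] we can choose characters $\chi_0,\dots,\chi_{d-1}$ and $\chi'_1,\dots,\chi'_{d-1}$ of analytic rank zero such that:
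\begin{itemize}
\item $\chi_i$ is odd exactly at $v_1,\dots,v_i$, and $\chi_i'$ has the opposite signs;
\item each is $1$ or $\alpha$ at $\fp$, and is trivial at the other bad primes;
\item their conductors are pairwise coprime away from $\fp$.
\end{itemize}
Put $\chi_d'=\chi_0$ and $L(\chi)=L(1,E^\chi/F)$. Then
\[
L(\chi_0)^2=\prod_{i=1}^dL(\chi_{i-1})L(\chi_i')\Big/\prod_{i=1}^{d-1}L(\chi_i)L(\chi_i').
\]
Case (c) of Proposition \ref{CST} applies to the $i$-th factor of the numerator, with $v=v_i$ and sign $+$. Case (a) applies to the factors of the denominator.

In each case $\fD$ is empty or equal to $\{\fp\}$. The second possibility occurs for the $d$ factors of the numerator if $d$ is even, and for the $d-1$ factors of the denominator if $d$ is odd. For these factors the field at $\fp$ is always $K_\fp$, so the test vectors and orders are translates of each other, and $2^e/m(x)$ is the same modulo squares. As they are even in number, this term drops out. The other factors are odd in number and have $m(x)\equiv m(E)$. We obtain
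\[
\kappa(E)\equiv\Big(L(\chi_0)\sqrt{D_F\,\cN\ff_{\chi_0}}\Big/\prod_v\Omega_v^+\Big)^2 .
\]
Up to a rational factor, the number in parentheses is the quotient of $L(1,E^{\chi_0}/F)$ by its Deligne period. This $L$-function belongs to a Hecke character of $F(i)$ with values in $\Q(i)$. After restriction of scalars to $\Q$, the motive of that character is the motive of $E^{\chi_0}$ with coefficients extended to $\Q(i)$. Blasius [Bl] proved Deligne's conjecture for Hecke characters of CM fields. So the quotient lies in $\Q(i)$, and it is real.
\end{proof}

\section{Certain triple product $L$-values}

The main result of this section compares the invariants of two curves.

\begin{theorem}\label{compare}
Let $E$ and $E'$ be modular elliptic curves over $F$, with representations $\Pi$ and $\Pi'$, and let $r$ be a prime number. Suppose that:
\begin{enumerate}
\item[(i)] $\Pi$ and $\Pi'$ are in the discrete series at a prime $\fp$. There are a quadratic field extension $K_\fp/F_\fp$ and a character $\nu_\fp$ of $K_\fp^\times/F_\fp^\times$ of $r$-power order, such that the transfers of $\Pi_\fp$ and $\Pi'_\fp$ both contain the trivial character of $K_\fp^\times$, and neither contains $\nu_\fp^2$.
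\item[(ii)] At some prime $\fr$, the curve $E$ has good reduction and $E'$ has non-split multiplicative reduction.
\end{enumerate}
Then $\kappa(E)/\kappa(E')$ is the square of an element of $\Q(\mu_{r^\infty})$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{period}, assuming Theorem \ref{compare}]
Let $\fp$ be a multiplicative prime of $E$. Choose two curves $E_1,E_2$ as in Proposition \ref{CM}, for distinct primes $p_1,p_2$ prime to $\mathfrak n$, and choose $\fp_i\mid p_i$. Let $\fr$ be a prime of good reduction for $E$, $E_1$ and $E_2$.

By weak approximation, there are curves over $F$ with infinitely many $j$-invariants that have split multiplicative reduction at $\fp,\fp_1,\fp_2$ and non-split multiplicative reduction at $\fr$. Only finitely many $j$-invariants in $F$ are not modular [FLS, Theorem 5]. Let $E'$ be a modular curve of this kind.

Apply Theorem \ref{compare} to $E_i$ and $E'$ at $\fp_i$, with a ramified extension and a character of order $p_i$. By Proposition \ref{CM},
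\[
\sqrt{\kappa(E')}\in\Q(\mu_{p_1^\infty})\cap\Q(\mu_{p_2^\infty})=\Q .
\]
Next apply it to $E$ and $E'$ at $\fp$, with $K_\fp$ unramified. Both transfers are trivial on $K_\fp^\times$, so we only need $\nu_\fp^2\neq1$. The group $K_\fp^\times/F_\fp^\times$ has quotients $\Z_p$ and $\Z/(\cN\fp+1)$, where $p$ is the residue characteristic. We may therefore take $r=p$. We may also take for $r$ an odd prime factor of $\cN\fp+1$ if there is one, and $r=2$ otherwise. The two choices are distinct, so $\sqrt{\kappa(E)}\in\Q$.
\end{proof}

\bigskip

We now begin the proof of Theorem \ref{compare}, by choosing some auxiliary characters. Let $p_0$ be a large prime that splits completely in $F$. Choose a CM quadratic extension $K/F$ such that:
\begin{itemize}
\item its completion at $\fp$ is $K_\fp$;
\item no bad prime of $E$ or $E'$ splits in $K$;
\item exactly one prime $\fp_0$ above $p_0$ ramifies in $K$.
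\end{itemize}
The roots of unity in $K$ are then $\pm1$. Let $\eta$ be the character of $K/F$. Let $\fD(E)$ be the set of primes $\fq\neq\fp$ at which $\Pi_\fq$ has a transfer to the division algebra with a non-zero $K_\fq^\times$-fixed vector. The prime $\fr$ is not in $\fD(E)$, and it is in $\fD(E')$ exactly when it is inert. So we can arrange that $\#\fD(E)$ and $\#\fD(E')$ have the same parity.

Fix a CM type, that is, an extension to $K$ of each $v\in I$. Identify the torus $\TT=K^\times/F^\times$ with the norm one torus by $x\mapsto x/\bar x$. Let $\cU$ be the maximal compact subgroup of $\TT(\A_f)$, let $n_0$ be the order of $\TT(F)\backslash\TT(\A_f)/\cU$, and put $n=2n_0$. For $t\in\TT(\A_f)$ write $t^{n_0}\in\gamma\,\cU$ with $\gamma\in\TT(F)$, and put $\xi(t)=\gamma^2\in K^\times$. Then
\[
\xi_v(t)=v(\xi(t_f))\,v(t_v)^{-n}\qquad(v\in I)
\]
is a character of $\TT(F)\backslash\TT(\A)$. It is trivial on $\cU$ and at the real places other than $v$.

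Next take the character of $\TT(F_\infty)\cU$ that is $\nu_\fp$ at $\fp$, has order at most two at $\fp_0$, and is trivial elsewhere. We choose the component at $\fp_0$ so that the character is trivial on $-1$; for odd $r$ this component is trivial. The character extends to one of finite order on $\TT(F)\backslash\TT(\A)$. Let $\nu$ be the $r$-primary part of an extension.

Finally let $\fl$ be a prime of $F$ that is inert in $K$, with $F_\fl=\Q_\ell$. We take $\ell$ prime to $nrD_K$ and to both conductors. Then
\[
\TT(F)\backslash\TT(\A)/\TT(F_\infty)\cU^{\fl}=\Delta\times\Gamma,
\]
where $\Delta$ is finite of order prime to $\ell$, and $\Gamma\cong\Z_\ell$ is the pro-$\ell$ part of $\TT(F_\fl)$. Let $\mu$ be a character of $\Gamma$, extended trivially to $\Delta$. Let $\cS$ consist of $\fl$, the bad primes of $E$ and $E'$, and the primes ramified in $K$. No prime of $\cS$ splits in $K$.

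For a subset $S\subset I$ put $j(S)=0$ if $\#S+\#\fD(E)$ is odd, and $j(S)=1$ otherwise. Define
\[
\theta_S=\nu^{j(S)}\prod_{v\notin S}\xi_v,\qquad
L_E(S)=L^{\cS}\big(\tfrac12,\Pi\times\AI(\mu\theta_S^2)\big),
\]
where $L^{\cS}$ omits the factors at $\cS$ and at infinity. Define $L_{E'}(S)$ in the same way.

\begin{lemma}\label{key}
The character $\mu$ can be chosen so that $L_E(S)\neq0$ and $L_{E'}(S)\neq0$ for all $S\subset I$.
\end{lemma}

This will be proved in section 4. That proof uses the facts \eqref{nonzero}, (C) and (Sh) below, which hold for any $\mu$.

\bigskip

For non-empty $W\subset I$, let $B_W$ be the quaternion algebra that is ramified at $W$, and also at $\fp$ if $\#W$ is odd, and nowhere else. Its finite adeles depend only on the parity of $\#W$, and we identify them accordingly. Let $k=(k_v)$ be a tuple of positive integers of the same parity, with $k_v\geq2$ on $W$. Let $M_k(W)$ be the space of automorphic forms on $B_W^\times$ that take values in $\bigotimes_{v\in W}\operatorname{Sym}^{k_v-2}$ and are holomorphic of weight $k_v$ at each $v\notin W$.

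Let $S,T$ be disjoint subsets of $I$ with $W=S\cup T$ non-empty, and put
\[
g=\AI(\mu\theta_S\theta_T),\qquad h=\AI(\theta_S\theta_T^{-1}).
\]
These representations depend only on the \emph{unordered} pair $\{S,T\}$. They are cuspidal and self-dual, with central character $\eta$, and
\[
L^{\cS}(\tfrac12,\Pi\times g\times h)=L_E(S)L_E(T).
\]
On $W$ both have weight $2n+1$. Outside $W$, the weight of $g$ is $4n+1$ and that of $h$ is $1$. Their components at $\fq\in\cS$ depend only on $\{j(S),j(T)\}$. If $\fq=\fp$ and $\#W$ is odd, both components are supercuspidal. In all other cases $h_\fq$ is induced from $(\alpha,\alpha\eta_\fq)$ for a quadratic character $\alpha$.

Let $V(\Pi)$, $V(g)$, $V(h)$ be the corresponding irreducible submodules of the spaces $M_k(W)$. On each of them there is a non-degenerate invariant bilinear form
\[
(y,y')=\int\langle y(b),y'(bJ)\rangle\,db .
\]
Here $db$ is Tamagawa measure modulo the centre, $J=\operatorname{diag}(-1,1)$ at the real places outside $W$, and $\langle\,,\rangle$ is the invariant pairing on the values. For $f\in V(\Pi)$ and $z\in V(h)$, let $[f,z]$ be the Rankin--Cohen bracket of order $2n-1$ at each $v\notin W$. It is a holomorphic form of the same weight as $g$. Put
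\[
\mathcal I_E(f,y,z)=([f,z],y),\qquad y\in V(g).
\]
We claim that
\begin{equation}\label{nonzero}
\mathcal I_E\neq0\iff L_E(S)L_E(T)\neq0 .
\end{equation}
By [HK, Ic], the central value is non-zero exactly when the trilinear period is non-zero on some quaternion algebra. That algebra must carry the local trilinear forms, which are unique up to scalars [Pr, Lo]. It is therefore ramified at $W$, where the weights are balanced. It is split at the other real places and wherever $h$ is a principal series. So it is $B_W$. The bracket picks out the constituent of weight $4n+1$ in a tensor product of two holomorphic representations, so the archimedean trilinear forms do not vanish on our vectors. This proves the claim.

\bigskip

We need two known results on automorphisms $\sigma$ of $\C$. For the first, let the finite adeles act in odd weight through the twist by $|\nr|^{1/2}$.

\begin{itemize}
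\item[(C)] There are $\sigma$-linear bijections $\sigma:M_k(W)\to M_{\sigma k}(\sigma W)$, equivariant for the finite adeles. They commute with Rankin--Cohen brackets, up to constants depending only on $\sigma$, $W$ and the weights.
\end{itemize}
For $W=I$ this is the action of $\sigma$ on the values of algebraic modular forms. Otherwise it is the conjugation theorem for Shimura varieties and automorphic vector bundles [Mi2, II.4, III.4--5]. The conjugation isomorphism respects the standard principal bundle, its flat connection and its map to the compact dual. It therefore respects tensor products and equivariant differential operators. For $W=I\setminus\{v\}$ the varieties are the curves $X\otimes_{F,v}\C$, and in weight two $\sigma$ is the natural action on differentials.

\begin{itemize}
\item[(Sh)] Let $\mathbf g$ be a Hilbert newform of parallel weight $k\geq3$, with $k$ odd. Let $\mathbf f$ be a form of parallel weight two, with rational coefficients and trivial character. Then the value of the Rankin--Selberg series of $\mathbf g$ and $\mathbf f$ at the centre $(k+1)/2$, divided by a non-zero period depending only on $\mathbf g$, is equivariant under $\Aut(\C)$.
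\end{itemize}
This is [Sh, Theorem 4.2]. We apply it to the newform of $\AI(\mu\theta_\emptyset^2)$, which has parallel weight $4n+1$, and to the newforms of $E$ and $E'$ with their Euler factors at $\cS$ removed.

\bigskip

From now on $\mu$ is as in Lemma \ref{key}, and we put $\rho(S)=L_E(S)/L_{E'}(S)$. Call $\sigma$ \emph{admissible} if it preserves the CM type and fixes all roots of unity of $r$-power or $\ell$-power order. Such a $\sigma$ fixes $\mu$ and $\nu$, and carries the finite part of $\theta_S$ to that of $\theta_{\sigma S}$. By strong multiplicity one, the maps in (C) carry the spaces $V(\Pi)$, $V(g)$, $V(h)$ for $\{S,T\}$ to those for $\{\sigma S,\sigma T\}$. By (Sh), $\sigma$ fixes $\rho(\emptyset)$.

We next fix local models at $\fq\in\cS$, once for each value of $\{j(S),j(T)\}$. The models of $g_\fq$ and $h_\fq$, and the invariant bilinear pairings on them, are the same for $E$ and $E'$.

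If $B_W$ is split at $\fq$, fix an additive character $\psi$ of conductor $\mathcal O_{F,\fq}$. We take the $\psi$-Whittaker model of $\Pi_\fq$, the $\bar\psi$-Whittaker model of $g_\fq$, and the induced model of $h_\fq$. Put $a(y)=\operatorname{diag}(y,1)$. On the Whittaker models the pairing is $\int W(a(y))W'(a(-y))\,d^\times y$, where the units have volume one. On the induced model it is the integral of the product over the maximal compact subgroup. The base vector $x_\fq\in\Pi_\fq$ is the normalized newvector $W_\fq^0$.

If $B_W$ is ramified at $\fq$, so that $\fq=\fp$, we take the rational model of the transfer of $\Pi_\fp$ from section 2, and any non-zero rational vector $x_\fp$. We normalize the pairing by $(x_\fp,x_\fp)=(W^0_\fp,W^0_\fp)$, which is a rational number. We take any models of the transfers of $g_\fp$ and $h_\fp$.

By uniqueness of trilinear forms, there is a linear form $\lambda_\fq$ on the tensor product of the three models such that
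\[
\int_{B_\fq^\times/F_\fq^\times}(b\Phi,\Phi')\,db=\lambda_\fq(\Phi)\lambda_\fq(\Phi').
\]
It is determined up to sign, and it is non-zero by \eqref{nonzero} and Ichino's formula [Ic].

\begin{lemma}\label{local}
Let $\sigma$ be admissible. There are $\sigma$-linear equivariant bijections $s$ of the three models (for the twisted action on the last two), with $sx_\fq=x_\fq$, such that
\[
\lambda_\fq(s\Phi)=c_\fq\,\sigma(\lambda_\fq(\Phi)).
\]
The constants $c_\fq$ for $E$ and for $E'$ are equal up to sign. If $B_W$ is split at $\fq$, the sign of $\lambda_\fq$ can be chosen, independently of $\sigma$, so that they are equal.
\end{lemma}

\begin{proof}
Put $\varepsilon(b)=\sigma(|\nr b|^{1/2})/|\nr b|^{1/2}=\pm1$.

First suppose that $B_W$ is ramified at $\fq$. Let $s$ be $1\otimes\sigma$ on the rational model, and any $\sigma$-linear equivariant bijections on the other two. By uniqueness, the pairings on these two satisfy $(sy,sy')=c\,\sigma((y,y'))$, with constants $c$ independent of the curve. Their matrix coefficients each acquire the factor $\varepsilon(b)$, and these two factors cancel. The integral is a finite sum, and we may give the group volume one. So $c_\fq^2$ is independent of the curve.

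Now suppose that $B_W$ is split at $\fq$. Consider the Rankin--Selberg integral
\[
Z(W\otimes W'\otimes\varphi)=\int_{F_\fq^\times N\backslash\GL_2(F_\fq)}W(b)W'(b)\varphi(b)\,db ,
\]
where $N$ is the upper unipotent subgroup and the measure is rational in Iwasawa coordinates. All three representations are tempered. By [MV, Lemma 3.4.2], the integral of the hermitian matrix coefficient of $\Phi$ is $|Z(\Phi)|^2$ times a constant depending only on $F_\fq$. Our bilinear pairings are obtained from the hermitian ones by the antilinear involutions $W(b)\mapsto\overline{W(a(-1)b)}$ and $\varphi\mapsto\bar\varphi$. These change $Z$ to $\alpha(-1)\overline Z$. So we may take $\lambda_\fq=CZ$, with $C$ independent of the curve.

Let $u$ be the unit with $\sigma\psi(x)=\psi(ux)$. Define
\begin{gather*}
sW(b)=\sigma\big(W(a(u)^{-1}b)\big),\qquad
sW'(b)=\varepsilon(b)\,\sigma\big(W'(a(u)^{-1}b)\big),\\
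s\varphi(b)=\varepsilon(b)\,\sigma(\varphi(b)).
\end{gather*}
These maps preserve the models, and $sW_\fq^0=W_\fq^0$. Grouping by the valuation of $\det b$, we can write $Z(\Phi)$ as the value at $1$ of a power series that represents a rational function and converges absolutely there. The substitution $b\mapsto a(u)b$ gives $Z(s\Phi)=\alpha(u)\sigma(Z(\Phi))$, coefficient by coefficient. So $c_\fq=\alpha(u)C/\sigma(C)$ for both curves.
\end{proof}

\bigskip

The base vectors, together with the spherical vectors outside $\cS$, determine a line in $V(\Pi)$. Choose a generator $f_W$ of it, as follows. The form $f_I$ is $\Q$-valued. The forms $f_{I\setminus\{v\}}$ are the base changes by $v$ of a single differential $x^*\omega$, where $x:X\to E$ is defined over $F$. For other $W$ the choice is arbitrary. Then
\begin{equation}\label{fW}
\sigma f_I=f_I,\qquad\sigma f_{I\setminus\{v\}}=f_{I\setminus\{\sigma v\}},\qquad\sigma f_W\in\C^\times f_{\sigma W}.
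\end{equation}
Let $\cP_0(E)$ be the Petersson norm of the normalized newform for Tamagawa measure. Put
\[
q_W(E)=(f_W,f_W)/\cP_0(E),\qquad Q(W)=q_W(E)/q_W(E').
\]

\begin{lemma}\label{roots}
There are non-zero complex numbers $t(S,T)=t(T,S)$ such that
\begin{equation}\label{tsquare}
t(S,T)^2=\rho(S)\rho(T)Q(S\cup T),
\end{equation}
with the following property. For each admissible $\sigma$ there are constants $\beta_W$ and a sign $\gamma$ such that
\begin{equation}\label{tconj}
t(\sigma S,\sigma T)=\beta_{S\cup T}\cdot\sigma(t(S,T)),\qquad\beta_I=\gamma^d,\quad\beta_{I\setminus\{v\}}=\gamma^{d-1}.
\end{equation}
\end{lemma}

\begin{proof}
Restrict to vectors that are spherical outside $\cS$. Identify this part of $V(\Pi)$ with the tensor product of the local models, so that $f_W$ corresponds to $\bigotimes x_\fq$. For $g$ and $h$ choose any such identifications, the same for both curves. Then $\mathcal I_E=c_E\bigotimes_{\fq\in\cS}\lambda_\fq$ for a constant $c_E\neq0$. Put $t(S,T)=c_E/c_{E'}$. This does not depend on the identifications for $g$ and $h$.

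Ichino's formula [Ic] expresses the product of two global trilinear periods as $L(\frac12,\Pi\times g\times h)$, divided by the three adjoint $L$-values at $1$, times the normalized local integrals of matrix coefficients. Apply it to our vector and its translate by $J$, which have the same period. We get
\[
c_E^2=C\cdot\frac{L_E(S)L_E(T)\,(f_W,f_W)}{L^{\cS}(1,\Pi,\Ad)\prod_{\fq\in\cS}(W_\fq^0,W_\fq^0)} .
\]
The constant $C$ collects the terms that depend on $g$, $h$, the measures and the archimedean vectors, so it is the same for $E'$. By the Rankin--Selberg method, the denominator is $\cP_0(E)$ times a constant depending only on $F$ and $\cS$. This gives \eqref{tsquare}.

The value $\mathcal I_E(f,y,z)$ is the pairing of $y$ with the projection of $[f,z]$ to $V(g)$. By (C), $\sigma$ commutes with this projection, and it commutes with the bracket up to a constant. By uniqueness, it commutes with the pairing on $V(g)$ up to a constant. So
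\[
\mathcal I_E(\sigma f,\sigma y,\sigma z)=C'\,\sigma(\mathcal I_E(f,y,z)),
\]
with $C'$ independent of the curve.

By Schur's lemma, $\sigma$ is a scalar multiple of $\bigotimes s$ on each of the three spaces. The scalars for $g$ and $h$ cancel in the quotient $t$. Those for $\Pi$ and $\Pi'$ depend only on $W$, and they equal $1$ in the first two cases of \eqref{fW}. By Lemma \ref{local}, the constants $c_\fq$ also cancel, except for a sign $\gamma$ at $\fp$ when $\#W$ is odd. All pairs with $\#W$ odd have $\{j(S),j(T)\}=\{0,1\}$, so they use the same local data and give the same sign. This proves \eqref{tconj}.
\end{proof}

\bigskip

We can now finish the proof of Theorem \ref{compare}. Put $a(S)=\rho(S)/\rho(\emptyset)$ and
\begin{gather*}
u(S,T)=\frac{t(S,T)}{t(S\cup T,\emptyset)},\qquad
w_v=\frac{t(\{v\},I\setminus\{v\})}{t(I\setminus\{v\},\emptyset)},\qquad
w=\frac{t(I,\emptyset)}{\rho(\emptyset)} .
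\end{gather*}
By Lemma \ref{roots}, for admissible $\sigma$,
\begin{align*}
u(S,T)^2&=a(S)a(T)/a(S\cup T),&\sigma u(S,T)&=u(\sigma S,\sigma T),\\
w_v^2&=a(\{v\})\,Q(I)/Q(I\setminus\{v\}),&\sigma w_v&=\gamma\,w_{\sigma v},\\
w^2&=a(I)\,Q(I),&\sigma w&=\gamma^dw .
\end{align*}
A \emph{binary tree} $\mathcal T$ is obtained by dividing $I$ into an unordered pair of non-empty parts, dividing these in turn, and continuing until only single places remain. Let $u_{\mathcal T}$ be the product of $u(S,T)$ over all the divisions. Then $u_{\mathcal T}^2=\prod_va(\{v\})/a(I)$. So the number $z_{\mathcal T}=\prod_vw_v/(u_{\mathcal T}w)$ satisfies
\begin{equation}\label{z}
z_{\mathcal T}^2=\frac{Q(I)^{d-1}}{\prod_vQ(I\setminus\{v\})},\qquad\sigma z_{\mathcal T}=z_{\sigma\mathcal T}.
\end{equation}
In particular $z=z_{\mathcal T}$ is independent of $\mathcal T$ up to sign.

We claim that
\begin{equation}\label{zkappa}
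z^2\equiv\kappa(E)/\kappa(E').
\end{equation}
Up to constants depending only on $F$, we have
\[
(f_I,f_I)=\frac{m(f_I)}{M},\qquad(f_{I\setminus\{v\}},f_{I\setminus\{v\}})=\frac{m(x)A_v}{M'},
\]
where $M$ and $M'$ are the rational masses of the two levels. For the second formula, note that translation by $J$ takes $f_{I\setminus\{v\}}$ to minus its complex conjugate, because $x^*\omega$ is defined over $F$ [MS].

One of these two kinds of algebra is ramified at $\fp$. Its rational factor, $m(f_I)/M$ or $m(x)/M'$, occurs in $z^2$ with the even exponent $d-1$ or $-d$. The other kind is split at all finite places, and its factor occurs with an odd exponent. For it, $m$ is $m(E)$ and the mass is a constant times the index $[\GL_2(\widehat{\mathcal O}_F):U_0(\mathfrak n)]$. Also $\cP(E)$ is a constant times the product of $\cP_0(E)$ and this index. Since $\cP_0(E)$ occurs in $z^2$ with exponent $1$, we obtain \eqref{zkappa}.

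Next, every admissible $\sigma$ fixes $z$. Indeed $\sigma z=\pm z$ by \eqref{z}, so we may replace $\sigma$ by an odd power, and assume that it permutes $I$ with $2$-power order. There is then a $\sigma$-stable tree. If $\sigma$ is not transitive on $I$, divide $I$ into two stable parts and treat each by induction. If it is transitive, divide $I$ into the two orbits of $\sigma^2$, choose a $\sigma^2$-stable tree on one of them, and carry it to the other by $\sigma$. For a stable tree, \eqref{z} gives $\sigma z=z$.

Elements of $\Aut(\C/\overline\Q)$ are admissible, so $z$ is algebraic. By \eqref{zkappa}, the Galois closure $H$ of $F(z)$ over $\Q$ does not depend on the auxiliary choices. We may therefore make those choices again, with $p_0$ and $\ell$ unramified in $H$.

Let $\sigma_0$ be an automorphism of $H(\mu_{r^\infty})$ that fixes $\mu_{r^\infty}$. It extends to an automorphism of $\C$ that fixes $\mu_{\ell^\infty}$. Write $K=F(\sqrt\delta)$. The inertia groups above $p_0$ act trivially on $H(\mu_{r^\infty},\mu_{\ell^\infty})$. Since only $\fp_0$ ramifies in $K$ above $p_0$, they change the sign of any one of the $d$ numbers $\sqrt{v(\delta)}$ while fixing the others. So the extension can be adjusted to preserve the CM type, and it is then admissible. Hence $\sigma_0z=z$, and $z\in\Q(\mu_{r^\infty})$. This proves Theorem \ref{compare}, subject to Lemma \ref{key}.

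\section{Completion of the proofs}

We still have to prove Lemma \ref{key}. We first treat one $L$-value at a time, using Ratner's theorem in the manner of Vatsal and of Cornut--Vatsal [CV]. Their results concern characters of finite order, so we give the argument for our characters. The notation is that of section 3.

\begin{proposition}\label{ratner}
Let $S\subset I$. For every sufficiently large integer $m$, there is a character $\mu$ of $\Gamma$ of exact order $\ell^{2m}$ with $L_E(S)\neq0$. The same holds for $E'$.
\end{proposition}

\begin{proof}
Put $\vartheta=\theta_S^2$. Let $B$ be the quaternion algebra ramified at $S$, at $\fD(E)$, and also at $\fp$ if $j(S)=0$. These places are even in number, by the definition of $j(S)$. Embed $K$ in $B$.

By hypothesis (i) of Theorem \ref{compare} and the theorem of Tunnell--Saito, the transfer of $\Pi$ to $B^\times$ contains a non-zero form $f$ with two properties. It transforms under $\TT(F_\infty)\cU^\fl$ by $\vartheta^{-1}$. It is also fixed by a maximal compact subgroup $\GL_2(\Z_\ell)$ at $\fl$ that contains $\mathcal O_{K,\fl}^\times$. Choose representatives $\delta\in\A_K^\times$ for $\Delta$, and put
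\[
\Phi(b)=\sum_{\delta\in\Delta}\vartheta(\delta)f(\delta b),\qquad b\in\GL_2(\Q_\ell).
\]
This is a function on the vertices of the Bruhat--Tits tree, whose origin we call $o$. The period of the translate $bf$ against $\vartheta\mu$ is a non-zero multiple of $\int_\Gamma\mu(\gamma)\Phi(\gamma b)\,d\gamma$. By Waldspurger's formula, $L_E(S)\neq0$ if this integral is non-zero.

The stabilizer in $\Gamma$ of a vertex at distance $k\geq1$ from $o$ is $\Gamma^{\ell^{k-1}}$. It permutes transitively the neighbours of that vertex at distance $k+1$. So it suffices to find two vertices at distance $2m+1$ that have a common neighbour at distance $2m$, and at which $\Phi$ takes different values.

Let $u(t)$, $t\in\Q_\ell$, be a one-parameter unipotent subgroup of $\SL_2(\Q_\ell)$, scaled so that $u(t)$ fixes $o$ exactly when $t\in\Z_\ell$. Let $bo$ and $b'o$ be distinct neighbours of $o$, neither of them in the direction of the end fixed by $u$. If $|t|=\ell^m$, then $u(t)bo$ and $u(t)b'o$ are two vertices in the required position. Put $f^\flat=bf-b'f$. It is non-zero, because $\Pi_\fl$ is infinite-dimensional. Let $G$ be the norm one group of $B$, and define $f_\delta(y)=f^\flat(y\delta)$ for $y\in G(\A)$. Then
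\begin{equation}\label{diff}
\Phi(u(t)b)-\Phi(u(t)b')=\sum_{\delta\in\Delta}\vartheta(\delta)f_\delta\big(\delta_\fl u(t)\delta_\fl^{-1}\big).
\end{equation}
By strong approximation, the $f_\delta$ are bounded continuous functions on a space
\[
Y=\Lambda\backslash\big(G(F\otimes\R)\times G(F\otimes\Q_\ell)\big),
\]
where $\Lambda$ is a $\{\infty,\ell\}$-arithmetic lattice. Each has mean zero.

The $f_\delta$ are not all zero. Suppose that they were. The group $\Gamma$ is represented by elements of $G(F_\fl)$, so $f^\flat$ would vanish on $B^\times G(\A)\A_K^\times$. This set is the kernel of $\eta\circ\nr$. It would follow that $\Pi\cong\Pi\otimes\eta$, which is false because $\Pi$ is unramified at $\fp_0$.

We claim that $u$ can be chosen so that the orbit $(\delta_\fl u(t)\delta_\fl^{-1})_\delta$ is equidistributed in $Y^\Delta$, for averages over $|t|\le\ell^m$. Granting this, the mean square of \eqref{diff} over $|t|\leq\ell^m$ tends to $\sum_\delta\|f_\delta\|^2>0$. The mean square over $|t|=\ell^m$ then has the same limit, and the proposition follows.

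By Ratner's theorem [Ra], the orbit is equidistributed in its closure. By [To, Theorem 1], the closure is the orbit of a subgroup of finite index in $\mathbf L(\R)\times\mathbf L(\Q_\ell)$. Here $\mathbf L$ is a $\Q$-subgroup of $(\operatorname{Res}_{F/\Q}G)^\Delta$ whose $\Q_\ell$-points contain our one-parameter group. The group $G(F\otimes\R)\times G(F\otimes\Q_\ell)$ has no proper closed subgroup of finite index. So we only have to choose $u$ for which $\mathbf L$ cannot be a proper subgroup.

There are uncountably many nilpotent lines in $\mathfrak{sl}_2(\Q_\ell)$, and any two of them generate $\mathfrak{sl}_2(\Q_\ell)$. There are only countably many Lie $\Q$-subalgebras of $(B^0)^\Delta$, where $B^0$ consists of the elements of trace zero. So it is enough to show that a $\Q$-subalgebra $\mathfrak h$ is all of $(B^0)^\Delta$ if $\mathfrak h\otimes\Q_\ell$ contains $(\Ad(\delta_\fl)X)_\delta$ for every $X\in\mathfrak{sl}_2(F_\fl)$.

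Such an $\mathfrak h$ maps onto each factor $B^0$, since no non-zero $\Q$-linear form on $B^0$ vanishes on $B^0\otimes_FF_\fl$. The Lie algebra $B^0$ is simple over $\Q$. If $\mathfrak h$ is proper, Goursat's lemma shows that its image in some pair of factors $\delta\neq\delta'$ is the graph of an automorphism of $B^0$. This automorphism acts on $B^0\otimes_FF_\fl$ as $\Ad(\delta'_\fl\delta_\fl^{-1})$. Hence it is $F$-linear, and it is conjugation by an element of $B^\times$. That element commutes with $K$, so it lies in $K^\times$. Thus $\delta'_\fl\delta_\fl^{-1}\in K^\times F_\fl^\times$.

The class of $\delta'\delta^{-1}$ is therefore represented by some $t\in\TT(\A_f)$ with $t_\fl=1$. A power of $t$ lies in $\TT(F)\TT(F_\infty)\cU^\fl$, and the component at $\fl$ shows that it lies in $\cU^\fl$. As $\cU^\fl$ is the maximal compact subgroup away from $\fl$, we get $t\in\cU^\fl$. So $\delta=\delta'$, a contradiction. This proves the claim.
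\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Choose $m$ so large that Proposition \ref{ratner} applies to both curves and to all $S$. We show that every $\mu$ of exact order $\ell^{2m}$ has the required property.

The prime $\ell$ is unramified in $K$ and different from $r$. So all these characters are conjugate under automorphisms $\sigma$ of $\C$ that fix $\mu_{r^\infty}$ and every conjugate of $K$. Such a $\sigma$ acts trivially on $I$ and fixes the finite part of each $\theta_S$. By (Sh), $L_E(\emptyset)\neq0$ for every such $\mu$.

Now let $S\neq\emptyset$, and take a $\mu$ for which $L_E(S)\neq0$. By \eqref{nonzero}, applied to the pair $\{S,\emptyset\}$, the brackets of $V(\Pi)$ and $V(h)$ have a non-zero projection to $V(g)$. By (C), this remains true when $\mu$ is replaced by $\sigma\mu$. So \eqref{nonzero} shows that $L_E(S)\neq0$ for $\sigma\mu$ as well. The argument for $E'$ is the same.
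\end{proof}

This completes the proof of Theorem \ref{compare}, and with it the proofs of Theorem \ref{period}, Theorem \ref{main} and Corollary \ref{cor}.

\end{document}
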